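\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfw}{\mathsf w}
\newcommand{\sK}{\mathsf K}
\newcommand{\sW}{\mathsf W}
\newcommand{\bb}{\mathbf b}
\newcommand{\bo}{\mathbf o}
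\newcommand{\bB}{\mathbf B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Universality for the two-body random ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two-body random ensemble describes $n$ identical fermions or bosons in $N$ orbitals with a Gaussian pair interaction. Its Hamiltonian has of order $N^n$ eigenvalues but depends on only of order $N^4$ random variables. Whether its local statistics are of Wigner--Dyson type has been debated since the model was introduced in 1970--71, and Poisson statistics were predicted for large $n$. We settle the question for the unitary ensemble. For every fixed $n$, as $N\to\infty$, the correlation functions converge to those of the sine process at every energy where the limiting density is positive. We also prove a local law down to nearly the level spacing, and complete delocalization of the bulk eigenvectors. The main new ingredient is an induction on scales for the covariance of the interaction in the eigenbasis of the Hamiltonian.
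\end{abstract}

{\bf AMS Subject Classification:} 60B20, 81Q50, 46L54

\medskip
{\it Keywords:} Embedded ensemble, two-body interaction, local law, sine kernel.

\section{Introduction}

Erd\H os, Yau and Yin \cite{EYY} proved bulk universality for generalized Wigner matrices with entries as singular as Bernoulli variables. Their proof has three parts:
\begin{enumerate}
\item a local law on nearly optimal scales;
\item universality in the presence of a small GUE or GOE component;
\item a comparison of Green functions which removes that component.
\end{enumerate}
They identified the first part as the one that depends on the model, and they asked how singular an ensemble can be and still be universal.

The oldest form of this question comes from Wigner's own application. A Wigner matrix is meant to model a heavy nucleus, but it couples all particles at once, whereas nucleons interact mainly in pairs. French and Wong \cite{FW} and Bohigas and Flores \cite{BF} therefore introduced the \emph{two-body random ensemble}. Here only the pair interaction is a random matrix, and it is lifted to the space of $n$ identical particles. In the form given by Mon and French \cite{MF} it is called the embedded Gaussian ensemble.

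Numerical work on small systems showed Wigner--Dyson statistics. Benet, Rupp and Weidenm\"uller \cite{BRW1,BRW2} attributed this to the small size of the matrices. They argued that, as the number $N$ of orbitals tends to infinity, the statistics deviate from Wigner--Dyson once $n\gtrsim4$ and become Poissonian for large $n$. They also expected localization in Fock space. The same prediction was made for bosons \cite{ABRW}. Srednicki \cite{Sr} found a gap in the argument and concluded that the problem is open. See \cite{BW} for a review, and \cite{PPTW} for arguments in favour of Wigner--Dyson statistics.

In this paper we prove that the unitary two-body ensemble has sine kernel statistics for every fixed $n$. Two features put the model outside the scope of the usual methods.
(1) There are about $N^4$ random variables and $N^n$ eigenvalues. For $n\ge5$ the spectrum is confined to a lower dimensional set, and the matrix has no GUE component of any size.
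(2) Interactions of disjoint pairs commute. For $n\ge4$ the density is not a semicircle, and the resolvent does not solve the Dyson equation of the ensemble even on the global scale.

\section{Main results}

Let $\zeta_y$, $1\le y\le N^2$, be hermitian $N\times N$ matrices with $\tr\zeta_y\zeta_{y'}=\delta_{yy'}/N$. Let $g_a$, $a=(y,y')$, be independent standard Gaussians. Then $X=\sum_a g_a\,\zeta_y\otimes\zeta_{y'}$ is a GUE matrix on $\C^N\otimes\C^N$. Let $\cH$ be the antisymmetric or the symmetric subspace of $(\C^N)^{\otimes n}$. Let $P_n$ be the projection onto $\cH$, and let $D=\dim\cH\sim N^n/n!$. The \emph{two-body random ensemble} is the operator on $\cH$ given by
\be\label{defH}
H=\sum_{i\ne j}X^{(ij)}=\sum_ag_aO_a,\qquad O_{(y,y')}=\sum_{i\ne j}\zeta_y^{(i)}\zeta_{y'}^{(j)}.
\ee
Superscripts indicate the tensor factors acted on. For fermions, in second quantization,
$$H=\sum_{p<q,\;p'<q'}V_{pq,p'q'}\,a_p^\dagger a_q^\dagger a_{q'}a_{p'},$$
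where $V$ is a GUE matrix of size $\binom N2$. This is the ensemble EGUE(2) of \cite{BRW1}. For $n=2$ it is the GUE, so we fix $n\ge3$. We write $\lambda_i$ for the eigenvalues, $G(z)=(H-z)^{-1}$ and $m(z)=D^{-1}\tr G(z)$.

\begin{theorem}[Local law and delocalization]\label{thm:law}
The empirical eigenvalue distribution of $H$ converges weakly in probability to a continuous, compactly supported density $\varrho_n$. Let $I$ be a compact interval on which $\varrho_n>0$, and let $\alpha,p>0$. There is a sequence $\delta_N\to0$ such that, for large $N$ and every deterministic unit vector $x\in\cH$,
$$
\sup_{E\in I}\ \sup_{N^\alpha/D\le\eta\le N^{-\alpha}}\big|\im\la x,G(E+i\eta)x\ra-\pi\varrho_n(E)\big|\le\delta_N
$$
with probability at least $1-N^{-p}$. On this event every normalized eigenvector $u$ with eigenvalue in $I$ satisfies $|\la x,u\ra|^2\le CN^\alpha/D$.
\end{theorem}

By a union bound, the same estimate holds for $\im m$, and the bulk eigenvectors are completely delocalized in the occupation number basis.

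\begin{theorem}[Universality]\label{thm:univ}
Let $\varrho=\varrho_n(E)>0$. For every $k\ge1$ and every continuous compactly supported $f:\R^k\to\R$,
$$
\lim_{N\to\infty}\E\!\!\sum_{i_1,\dots,i_k\ \mathrm{distinct}}\!\!f\big(D\varrho(\lambda_{i_1}-E),\dots,D\varrho(\lambda_{i_k}-E)\big)
=\int_{\R^k}f(x)\det\Big(\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big)_{i,j=1}^k dx .
$$
\end{theorem}

\noindent{\bf Remark.} The open set $\{\varrho_n>0\}$ carries all of the limiting spectral mass. Since $n$ is arbitrary, the Poisson prediction fails in the dilute limit in which $N\to\infty$ first and then $n\to\infty$. We do not treat $n$ growing at a prescribed rate with $N$, real symmetric interactions, or non-Gaussian couplings.

\medskip
We follow the eigenvalues together with the operators $O_a$, compressed to a spectral window of width $\eta$. The proof has three ingredients.

\begin{enumerate}
\item[Step 1.] \emph{Large scales} (Sections \ref{sec:free} and \ref{sec:large}). The interactions involving one chosen particle act on the other particles as a free semicircular bath. An entropy inequality shows that no state in the bulk decouples from this bath. It follows that, at resolution $\eta=N^{-\gamma}$, the compressed $O_a$ no longer commute and behave like free semicircular elements.

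\item[Step 2.] \emph{Small scales} (Sections \ref{sec:small} and \ref{sec:err}). We add a small independent copy of $H$ and pass from $\eta$ to $N^{-c}\eta$. The control parameters lose no power of $N$, so the step can be repeated down to the level spacing. The reason is that a bounded number of creation operators of the new noise turns any vector into an almost uniformly mixed state of the window.

\item[Step 3.] \emph{Comparison} (Section \ref{sec:univ}). On the last scale the compressed covariance is that of a GUE matrix, up to a multiple of the identity. A Green function comparison then \emph{inserts} a GUE component, and Dyson Brownian motion applies.
\end{enumerate}

Finally we describe related work and the ideas that we borrow. Universality is known for mean field matrices with decaying correlations \cite{AEK,EKS}, for band matrices \cite{YY} and for polynomials in Wigner matrices \cite{Pol}. Loop equations give another approach \cite{BH}. In these models there are at least as many random variables as eigenvalues. For tensor GUE models of distinguishable particles, the global spectrum and the norm are treated in \cite{CY,CGH}.

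Decreasing $\eta$ while adding noise is the method of characteristics \cite{SW}. Measuring freeness by a crossing parameter goes back to \cite{Tro,BBH}. Our parameter is different, since theirs allows arbitrary insertions and is not small here. Fock space calculations for semicircular operators with matrix coefficients are classical, see \cite{Le}. The stability analysis in Section \ref{sec:free} is modelled on \cite{AEK}, but their flatness assumption is not available. Lemma \ref{lem:global} uses the polynomial method of \cite{CGTH}. The only universality result we use is that of Landon, Sosoe and Yau \cite{LSY}.

\medskip
\noindent{\bf Conventions.} An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-p})$ for every $p$. We write $Y\prec Y'$, for numbers or positive matrices, if $Y\le N^\nu Y'$ w.o.p.\ for every $\nu>0$. Our functions of $z$ have polynomially bounded Lipschitz constants, so by a net argument such bounds hold for all $z$ simultaneously.

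The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are unnormalized Schatten norms, and $s_2$ is the second largest singular value. The normalized trace is $\tau$, and $\tau_j$ is the normalized partial trace over particle $j$. Matrices on $\cH$ are identified with vectors of $\cH\otimes\overline\cH$. The letter $w$ denotes a real unit vector, and $O_w=\sum_aw_aO_a$. Let $F$ be the flip of two tensor factors and $\sK$ the projection onto the maximally entangled vector. Then
\be\label{zeta}
\sum_y\zeta_yY\zeta_y=\tau(Y),\qquad \sum_y\zeta_y\otimes\zeta_y=F/N,\qquad\sum_y\zeta_y\otimes\bar\zeta_y=\sK .
\ee
We put $\cS(Y)=\sum_aO_aYO_a$ and record
\be\label{basic}
\|\cS(1)\|\le C,\qquad\|O_w\|\le C/N,\qquad\mathbb P(\|X\|\ge u)\le e^{-cN^2u^2}\quad(u\ge3).
\ee
For hermitian $B_a$, the matrix Khintchine inequality gives
$$\E\Big\|\sum_a g_aB_a\Big\|\le C\sqrt{\log N}\,\Big\|\sum_a B_a^2\Big\|^{1/2}.$$
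We use it together with Gaussian concentration.

\section{Proof of Universality}\label{sec:univ}

We first state the full local law.

\begin{definition}\label{def:par}
For $z=E+i\eta$ let $d=D\eta$, $U=G|G|^{-1}$ and $Q=\im U=\eta|G|$, so that $Q^2=\eta\im G$. Define
\begin{gather*}
v_a=\frac{\tr O_aQ^2}{\tr Q^2},\qquad B_a=\eta^{-1/2}Q^{1/2}(O_a-v_a)Q^{1/2},\qquad \cC=\sum_aB_a\otimes B_a,\\
\Phi(Y)=\sum_aB_aYB_a,\qquad Z(Y)=\sum_{a,b}B_aYB_b\otimes|b\ra\la a|,\\
\sigma=\frac{\tr Q\Phi(U)}{\tr Q^2},\qquad\cE=\Phi(U)-\sigma Q .
\end{gather*}
Let $\cV$ be the span of $(Q\otimes Q)F$ and of all tensors $Q\otimes Y$ and $Y\otimes Q$. Let $\Delta$ be the component of $\cC$ orthogonal to $\cV$.
\end{definition}

The matrix $Q$ is a soft spectral window containing about $d$ eigenvalues, and $v$ is their mean velocity. The matrix $\cE$ is the non-scalar part of the self-energy, and $Z$ controls crossing pairings. The tensor $\Delta$ is the deviation of the covariance from that of a GUE matrix plus a scalar. We regard $\Phi$ as a self-adjoint operator on $\cH\otimes\overline\cH$.

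\begin{theorem}\label{thm:full}
Let $I$ be as in Theorem \ref{thm:law} and $\mu=N^{-1/2}$. There is $\gamma>0$ with the following property. For every $\alpha>0$ there is $\e=N^{-\beta}$, with $\beta>0$ and $\e^{20}\ge\mu+N^{-\alpha}$, such that the following hold uniformly for $E\in I$, $N^\alpha/D\le\eta\le\eta_*:=N^{-\gamma}$ and deterministic unit vectors $x$.
\begin{enumerate}
\item[\rm(A)] $\im\la x,Gx\ra=\pi\varrho_n(E)+o(1)$ and $c\le\im\sigma\le|\sigma|\le C$ w.o.p., and $|\la x,Gx\ra|\prec1$.
\item[\rm(B)] $\|\Delta\|_2\prec\mu d+\sqrt{\mu d}$.
\item[\rm(C)] $s_2(\Phi)+\|\cC\|\prec\e^5$.
\item[\rm(D)] $\|\cE\|_2\prec\e^4\sqrt d$.
\item[\rm(E)] $\|\cE\|+\|Z(U)\|\prec\e$.
\end{enumerate}
For $\eta_*\le\eta\le1$ we have $|\la x,Gx\ra|+\|\cS(\im G)\|\prec1$.
\end{theorem}

\begin{lemma}\label{lem:cons}
Suppose the conclusions of Theorem \ref{thm:full} hold at all heights at least $\eta$. Then, at height $\eta$,
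\begin{gather}
\tr Q^2\asymp d,\qquad \tr Q+\tr\Phi(1)\prec d,\qquad\la x,|G|x\ra\prec1,\qquad\Phi(1)\prec Q+\e,\label{cons1}\\
\sup_w\|B_w\|_2^2\prec1+\mu d\prec\e^{20}d,\qquad\sup_w\|B_w\|\prec\e^{1/4}.\label{cons2}
\end{gather}
If $z'$ is in the same domain, $|z'-z|\le C\eta$ and $\im z'\asymp\eta$, then $|v(z')-v(z)|^2\prec\mu\eta+D^{-1}$.
\end{lemma}

\begin{proof}
The bounds on $Q$ and $|G|$ follow from (A) and
\be\label{modG}
|G(E+i\eta)|\le C+C\int_\eta^1\im G(E+it)\,\frac{dt}t .
\ee
Since $\tr B_aQ=0$, the tensor $\cC$ is orthogonal to all $Q\otimes Y$ and $Y\otimes Q$. Let $\cG$ be the component of $(Q\otimes Q)F$ orthogonal to these tensors. Then $\|\cG\|_2\asymp d$ and $\la\cG,\cC\ra=\tr Q\Phi(Q)=\im\sigma\tr Q^2$. Hence
\be\label{CG}
\cC=\frac\vartheta d\,\cG+\Delta,\qquad\vartheta\asymp1 .
\ee
The Gram matrix $(\tr B_aB_b)$ has Hilbert--Schmidt norm $\|\cC\|_2\prec1+\mu d$. This gives the first bound in \eqref{cons2}. If $Q'$ denotes $Q$ at $z'$, then
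$$v_w(z')-v_w(z)=\sqrt\eta\,\frac{\tr B_wQ^{-1}Q'^2}{\tr Q'^2},$$
and the bound on $v$ follows by Cauchy--Schwarz.

Let $\cS_v$ be defined as $\cS$, with $O_a-v_a(z)$ in place of $O_a$. Let a subscript $t$ refer to the point $E+it$. Summing over dyadic scales gives $|v_t-v_\eta|^2\prec t$ for $\eta\le t\le\eta_*$. The imaginary part of (E) at height $t$ therefore yields
$$\cS_v(\im G_t)\prec1+\e Q_t^{-1}\le1+\e Q^{-1}.$$
For $t\ge\eta_*$ the left side is $\prec1$, because $|v|\le C/N$. Now $\Phi(1)=Q^{1/2}\cS_v(|G|)Q^{1/2}$, so \eqref{modG} gives $\Phi(1)\prec Q+\e$. For $t'\le t$ we have $Q_t^{-1}\im G_{t'}\le\im G_{t'}+|G_{t'}|$, so $\tr\im G_{t'}\,\cS_v(\im G_t)\prec D$. Using \eqref{modG} twice gives $\tr\Phi(1)\prec d$.

Finally, $\|B_wUB_w\|\le\|Z(U)\|$, so $\|Q^{1/2}B_w\|^2\prec\e$. Also $B_w^2\le\Phi(1)\prec Q+\e$. Use the first bound on $\{Q\ge\sqrt\e\}$ and the second on its complement.
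\end{proof}

We will often replace $v$ by a vector $\tilde v$ with $\delta_v:=|v-\tilde v|/\sqrt\eta\le1$. This adds $(v_a-\tilde v_a)Q/\sqrt\eta$ to $B_a$. The effect is as follows.
\be\label{shift}
\parbox{0.85\textwidth}{$\Phi$, $\cC$, $\Phi(U)$ and $Z(U)$ change by $O_\prec(\delta_v)$ in norm; $\Phi(U)$ changes by $O_\prec(\delta_v\sqrt d)$ in $\|\cdot\|_2$; and $\Delta$ does not change.}
\ee

\begin{proof}[Proof of Theorem \ref{thm:univ}]
It suffices to treat products $f$ of smooth nonnegative functions. Denote the sum in the theorem by $\cO(H,E)$, keeping $\varrho$ fixed when the second argument varies. It is a polynomial in linear statistics $\tr f_j(D(H-E))$, and $\cO\prec1$ by (A). Fix a small $\alpha>0$ and put
$$\eta_0=N^\alpha/D,\qquad s=N^{\alpha/2}/D,\qquad t=s/\eta_0=N^{-\alpha/2}.$$

\emph{Step 1. Removing the mean velocity.}
Let $H^\sharp=\sum g_aO_a$ be an independent copy of $H$. Let $\xi$ be an independent centred Gaussian scalar with standard deviation $N^{-2.1}$. The laws of $H$ and $H+\sqrt sH^\sharp+\xi$ are within $N^{-c}$ in total variation. Indeed, dilating $N^4$ Gaussians by $\sqrt{1+s}$ costs $O(sN^2)$, and $H$ contains an independent Gaussian multiple of the identity with standard deviation of order $N^{-2}$. So it is enough to average $\cO(H+\sqrt sH^\sharp,E'')$ over $E''$ against the density of $E-\xi$.

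Condition on $H$ and substitute $E''=E'+h(E')$, where $h(E')=\sqrt s\,v(E'+i\eta_0)\cdot g$. By \eqref{basic}, $|h|\prec\sqrt s/N\le N^{-2.4}$. Since $|\partial_EQ^2|\le2Q^2/\eta_0$, Lemma \ref{lem:cons} gives $|\partial_Ev|\prec\eta_0^{-1/2}$, and so $|h'|\prec\sqrt t$. Thus the substitution changes the weight by a factor $1+o(1)$, apart from a negligible Gaussian tail. It remains to find the limit of
$$\E_g\,\cO(H+\sqrt s\,\wh V,E'),\qquad \wh V=\sum_ag_a\big(O_a-v_a(E'+i\eta_0)\big),$$
uniformly for $E'=E+o(1)$ and for $H$ in an event of overwhelming probability.

\emph{Step 2. Green function comparison.}
Use Definition \ref{def:par} at $z_0=E'+i\eta_0$, so $d=N^\alpha$, and put $R=|G(z_0)|^{1/2}$. Let $W$ be a GUE matrix on $\cH$ with entries of variance $1/D$, and put $\wh W=W-\tr(WQ^2)/\tr Q^2$. The covariance tensor of $\sqrt{\eta_0}R\wh VR$ is $\cC$, and that of $\sqrt{\vartheta\eta_0}R\wh WR$ is $\vartheta\cG/d$. By \eqref{CG} their difference is $\Delta$, and $\|\Delta\|_2\prec N^{-1/5}$. Let $\Phi_W$ and $\Phi_\Delta=\Phi-\Phi_W$ be the corresponding maps. The norm of $\Phi_\Delta$ on $\cH\otimes\overline\cH$ is at most $\|\Delta\|_2$.

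We claim that there are a real number $a_0$, $|a_0|\prec1$, and $c_1>0$ independent of $\alpha$, with
\be\label{selfen}
\|\Phi_\Delta(U)+a_0Q\|\prec N^{-c_1}.
\ee
Let $z_1=E'+iN^{1/20}/D$ and $U_1=R^{-1}G(z_1)R^{-1}$. The resolvent identity gives $\|U-U_1\|_2\le CN^{1/40}$, so $\Phi_\Delta(U-U_1)$ is small. Apply Theorem \ref{thm:full} with $\alpha=1/20$ at $z_1$, and use \eqref{shift} and $Q\le Q(z_1)$. This gives $\Phi(U_1)=\sigma(z_1)Q+O_\prec(N^{-c_1})$. A direct computation gives $\Phi_W(U_1)=\vartheta m(z_1)Q+O(N^{-1/20})$. So \eqref{selfen} holds with a complex $a_0$. Its imaginary part is negligible, because $\im\Phi_\Delta(U)=\Phi_\Delta(Q)=O_\prec(N^{-1/5}\sqrt d)$ and $\|Q\|\ge\tr Q^2/\tr Q$.

For $0\le u\le1$ put
$$H_u=H+\sqrt{su}\,\wh V+\sqrt{s\vartheta(1-u)}\,\wh W+(1-u)sa_0,\qquad\wh G(z)=R^{-1}(H_u-z)^{-1}R^{-1}.$$
We have $\|R(H_u-H)R\|\prec\sqrt t$ and $\|R(H_u-H)R\|_2\prec\sqrt d$. A Neumann series gives $\|\wh G(z_0)\|\le2$ and $\|\wh G(z_0)-U\|_2\prec\sqrt d$. Expand twice around $z_0$ with the resolvent identity, and use $\tr R^2\prec D$. For $z=E'+\omega/D$ with $|\omega|\le C$ this gives
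$$\|\wh G(z)\|+\|\wh G(z)-U\|_2\prec N^{2\alpha}/|\im\omega| .$$
Consider a product of factors $D^{-1}\tr(H_u-z_j)^{-1}$ at such points. Put $\Gamma_j=\wh G(z_j)Q\wh G(z_j)/d$. By Gaussian integration by parts, the $u$-derivative of its expectation is a sum of expectations of
$$t\,\tr\big(\Phi_\Delta(\wh G(z_j))+a_0Q\big)\Gamma_j\qquad\text{and}\qquad t\,\tr\Delta(\Gamma_i\otimes\Gamma_j),$$
multiplied by the remaining factors. Write $\wh G=U+(\wh G-U)$ and use \eqref{selfen}. The derivative is then $O(N^{C_k\alpha-c_1}\prod_j|\im\omega_j|^{-3})$. We choose $\alpha$ so small that $C_k\alpha<c_1$. The Helffer--Sj\"ostrand formula, with almost analytic extensions of high order, gives
$$\E\,\cO(H_1,E')-\E\,\cO(H_0,E')\to0 .$$

\emph{Step 3. Dyson Brownian motion.}
We use \cite[Theorem 2.2]{LSY} in its hermitian version (see the remark following it). Suppose that a deterministic $D\times D$ matrix $H$ has polynomially bounded norm. Suppose also that $c\le\im m(E_1+i\eta)\le C$ for $|E_1-E|\le D^{-\delta}$ and $g_0\le\eta\le10$, where $g_0\ge D^{-1+\delta}$ and $\delta>0$. If $g_0D^\delta\le s'\le D^{-3\delta}$, then $H+\sqrt{s'}W$ has sine kernel correlations at each energy within $D^{-\delta}/2$ of $E$. The scaling is given by the density of the free convolution.

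Theorem \ref{thm:full}, with $\alpha/4$ in place of $\alpha$, verifies these assumptions for $g_0=N^{\alpha/4}/D$ and $s'=\vartheta s$. The free convolution satisfies $m_{fc}(z)=m(z+s'm_{fc}(z))$, so its density is $\varrho+o(1)$ by (A). Now $H_0$ differs from $H+\sqrt{s'}W$ by the constant $sa_0$ and by a random scalar of size $\prec\sqrt t/D$. We apply the cited theorem at the energy $E'-sa_0$. The random scalar is negligible, and the proof is complete.
\end{proof}

\section{The self-consistent equation}\label{sec:free}

This section is deterministic. Let $r=n-1$, and let $\cR$ be the antisymmetric or symmetric space of the particles $2,\dots,n$. On $\cR$ put $\sfc_y=\sqrt2\sum_{j\ge2}\zeta_y^{(j)}$ and
\be\label{S0}
\cS_0(Y)=\sum_y\sfc_yY\sfc_y=2r^2P_r\tau_2(Y)P_r .
\ee
Thus $\cS_0$ is positive semidefinite, and $\cS_0(1)=\varsigma$ is a scalar with $\varsigma=2r+O(1/N)$.

The map $Y\mapsto\sum_y[\sfc_y,[\sfc_y,Y]]$ equals $2(\varsigma-\cS_0)$. It is also $2/N$ times the Casimir operator of $U(N)$. On a nontrivial component with highest weight $\lambda$, $\sum\lambda_i=0$, the Casimir equals $\sum\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)\ge2N$. Since $\cR$ is irreducible, $\cS_0\le\varsigma-2$ on traceless matrices. Consequently
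\be\label{gap}
\sum_y\|Y\sfc_y-\sfc_yY'\|_2^2\ge c\min_{t\in\C}\big(\|Y-t\|_2^2+\|Y'-t\|_2^2\big).
\ee

Let $H^\circ$ be any hermitian matrix on $\cR$ with $\|H^\circ\|\le C$, and let $|z|\le C$. Consider the full Fock space spanned by the words in the letters $y$, with vacuum $|0\ra$ and left creation operators $l_y^*$. Put
$$A=\sum_yl_y\otimes\sfc_y,\qquad H_f=H^\circ+A+A^*,\qquad G_f=(H_f-z)^{-1},\qquad M=\la0|G_f|0\ra .$$
For $Y$ acting on $\cR$ we have $AYA^*=\cS_0(Y)$. By the Schur complement formula, $M^{-1}=H^\circ-z-\cS_0(M)$. Hence, with $\Lambda=\eta+\cS_0(\im M)$,
\be\label{fact0}
\im M=M\Lambda M^*=M^*\Lambda M,\qquad H_f-z=(1+AM)M^{-1}(1+MA^*).
\ee
In this section $L$ denotes a power of $\log N$ which may change from line to line. Its exponent depends only on $n$, on the bounds for $H^\circ$ and $z$, and on the constant $\kappa$ below.

\begin{lemma}\label{lem:bounds}
We have $\|\cS_0(M)\|+\|M^{-1}\|\le C$. If $\tau(\im M)\ge\kappa>0$, then $\Lambda\ge1/L$, $\im M\ge1/L$ and $\|M\|\le L$.
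\end{lemma}

\begin{proof}
Let $Y=\tau_2(M)$ and $h=\im Y$. Apply $\tau_2$ to the first identities in \eqref{fact0}, and use \eqref{S0} and the Kadison--Schwarz inequality. This gives $h\ge YhY^*$ and $h\ge Y^*hY$. So $\|h^{-1/2}Yh^{1/2}\|\le1$ and $\|h^{1/2}Yh^{-1/2}\|\le1$. By the three lines lemma $\|Y\|\le1$, which proves the first claim.

Let $t(u)$ be the fraction of eigenvalues of $\Lambda$ below $u$. Since $\Lambda\le C$ and $\tau(\Lambda)\ge\varsigma\kappa$, we have $t(u_0)\le t_0$ for constants $u_0>0$ and $t_0<1$. Let $u\le u_0$ and $t=t(u)$. By \eqref{fact0} and $\|M^{-1}\|\le C$, there is a projection $\Pi$ with $\tau(\Pi)=t$ and $\im M\ge cu(1-\Pi)$. Thus $\Lambda\ge cu(\varsigma-\cS_0(\Pi))$. Let $\delta$ be a small constant. Let $\Pi'$ be the spectral projection of $\Lambda$ below $c\delta\varsigma u$, and put $p=\tau(\Pi')$. Then
\be\label{trap}
\tau\big(\Pi'\cS_0(\Pi)\big)\ge(1-\delta)\varsigma p .
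\ee
By the gap of $\cS_0$, the left side is at most $\varsigma pt+(\varsigma-2)\sqrt{p(1-p)t(1-t)}$. For small $\delta$ this forces $p\le(1-c)t$.

For small $t$ we need more. Let $\omega$ be the normalized state $\Pi'/\tr\Pi'$, and let $\omega'$ be its marginal on $r-1$ particles. Strong subadditivity \cite{LR} and permutation invariance give $S(\omega')\ge\frac{r-1}rS(\omega)$ for the von Neumann entropy. So the entropy of $\omega'$ relative to the uniform state is at most $\frac{r-1}r\log(1/p)+C$. On the other hand, the observable $2r^2\tau_2(\Pi)/\varsigma$ lies between $0$ and $1$. It has mean $t$ in the uniform state, and by \eqref{trap} it has mean at least $1-\delta$ in $\omega'$. So the relative entropy is at least $(1-\delta)\log(1/t)-\log2$. We conclude that $p\le Ct^{1+c}$.

Thus $t(c'u)\le\min\{(1-c)t(u),\,Ct(u)^{1+c}\}$. After $O(\log\log N)$ iterations the fraction is below $1/\dim\cR$, hence zero. This proves $\Lambda\ge1/L$. The other bounds follow from \eqref{fact0} and $\im M^{-1}=-\Lambda$.
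\end{proof}

\begin{lemma}\label{lem:free}
Let $\tau(\im M)\ge\kappa$ and $\eta\le N^{-c}$.
\begin{enumerate}
\item[\rm(i)] $\|\partial_zM\|\le L$.
\item[\rm(ii)] If $Y$ acts on $\cR$ and $\tau(Y\im M)=0$, then
$$\|\eta^2G_f^*YG_f\|\le L\sqrt\eta\,\|Y\|,\qquad\big\|\la0|\im G_f\,Y\im G_f|0\ra\big\|_2\le L\|Y\|_2 .$$
\item[\rm(iii)] If $Y=\sum_aY_a\otimes\la a|$ is a row of hermitian matrices on $\cR$ with $\|Y\|\le C$ and $\sup_w\|Y_w\|\le C/N$, then $\|\eta G_f^*YG_f|0\ra\|\le L\sqrt\eta+L/(N\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M_+=M$, $M_-=M^*$ and
$$S_\pm=\Lambda^{1/2}M_\pm A^*\Lambda^{-1/2}=\sum_yl_y^*\otimes S_{\pm,y},\qquad\sfw=\Lambda^{1/2}(\im M)\Lambda^{1/2}.$$
By \eqref{fact0}, $S_\pm^*S_\pm=1-D_1$ and $\sum_yS_{\pm,y}\sfw S_{\pm,y}^*=\sfw-D_2^\pm$, where $\eta/L\le D_1,D_2^\pm\le L\eta$.

For $i,j\in\{\pm\}$ define $\cT_{ij}(Y)=S_i^*YS_j$, a map on matrices on $\cR$. It is a contraction in operator norm. We also use the norm $\|Y\|_\sfw^2=\tau(\sfw Y^*Y)$. Expanding the square and applying \eqref{gap}, with $Y^\flat=\Lambda^{-1/2}Y\Lambda^{1/2}$, we get
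\begin{align}
\|Y\|_\sfw^2+\|Y'\|_\sfw^2-2\re\la Y',\cT_{ij}Y\ra_\sfw&\ge\sum_y\|YS_{j,y}-S_{i,y}Y'\|_\sfw^2\nonumber\\
&\ge\frac1L\min_{t}\big(\|M_i^{-1}Y^\flat M_j-t\|_\sfw^2+\|Y'^\flat-t\|_\sfw^2\big).\label{dir}
\end{align}

\emph{Case $i\ne j$.} Take $Y'=Y$. The matrix $M_i^{-1}M_j-1=\pm2iM_i^{-1}\im M$ has an inverse of norm at most $L$. So \eqref{dir} gives $\re\la Y,(1-\cT_{ij})Y\ra_\sfw\ge\|Y\|_\sfw^2/L$. Hence $(1+\cT_{ij})/2$ contracts $\|\cdot\|_\sfw$ by a factor $1-1/L$. It is also a contraction in operator norm, and the two norms are equivalent up to $N^C$. Summing the geometric series shows that $(1-\cT_{ij})^{-1}$ is bounded by $L$ in both norms.

\emph{Case $i=j$.} Take $Y'=\cT_{ii}Y$. Then \eqref{dir} shows that $\cT_{ii}$ contracts by a factor $1-1/L$ on the space $\{\tau(\sfw Y)=0\}$. Define
$$\wt\cT(Y)=\cT_{ii}(Y)+D_1\,\tau(D_2^iY)/\tau(D_2^i).$$
This map is unital and completely positive, and it preserves $\tau(\sfw\,\cdot)$. It differs from $\cT_{ii}$ by at most $L\eta$ in both norms. As before, $(1-\wt\cT)^{-1}$ is bounded by $L$ in both norms on $\{\tau(\sfw Y)=0\}$. Moreover, for $k\ge L$ the power $\wt\cT^k$ is within $N^{-10}$ of $\tau(\sfw\,\cdot)/\tau(\sfw)$ in completely bounded norm. By Kadison--Schwarz, $\|\cT_{ii}\|_\sfw\le1-\eta/L$. The resolvent identity therefore shows that $(1-\cT_{ii})^{-1}$ is bounded by $L$ in $\|\cdot\|_\sfw$ on $\{\tau(\sfw Y)=0\}$.

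Write $Y^\sharp=\Lambda^{-1/2}Y\Lambda^{-1/2}$, so that $\tau(\sfw Y^\sharp)=\tau(Y\im M)$. Put $G_+=G_f$ and $G_-=G_f^*$. By \eqref{fact0},
\be\label{vac}
G_j|0\ra=\Lambda^{-1/2}(1+S_j)^{-1}\Lambda^{1/2}M_j|0\ra ,
\ee
and therefore
$$\la0|G_i^*YG_j|0\ra=M_i^*\Lambda^{1/2}\big[(1-\cT_{ij})^{-1}Y^\sharp\big]\Lambda^{1/2}M_j .$$
This proves (i) and the second bound in (ii).

Next, \eqref{fact0} and its adjoint give
$$(M^{-1}+A^*)G_f=(1+AM)^{-1},\qquad (M^{*-1}+A^*)G_f=(1+AM^*)^{-1}(H_f-\bar z)G_f .$$
The factor $(H_f-\bar z)G_f$ is unitary. Subtracting the two identities, we obtain
$$\eta G_f=(2i)^{-1}\Lambda^{-1/2}(X_+-X_-),\qquad\|X_\pm\|\le L,\qquad\|(1+S_\pm^*)X_\pm\|\le L\eta .$$
A contraction $S$ satisfies $\|(1+S)x\|^2\le2\re\la x,(1+S^*)x\ra$. Hence
\be\label{deep0}
\|(1+S_\pm)X_\pm\|\le L\sqrt\eta .
\ee
For each pair $i,j$ we can write $Y^\sharp=Y_1-S_i^*Y_1S_j+O(L\eta\|Y\|)$ with $\|Y_1\|\le L\|Y\|$. Then \eqref{deep0} gives $\|X_i^*Y^\sharp X_j\|\le L\sqrt\eta\|Y\|$, which completes (ii).

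For (iii), expand $(1+S_+)^{-1}$ in \eqref{vac}. The $k$-th term consists of words of length $k$, so $Y^\sharp$ applied to it is orthogonal to the range of $S_i^{k+1}$. By \eqref{deep0} it contributes at most $(k+1)L\sqrt\eta$. We use this for $k<k_0$, where $k_0$ is a suitable power of $\log N$. The remainder is at most $L\eta^{-1}\|Y^\sharp S_+^{k_0}\|$. Finally,
$$\|Y^\sharp S_+^{k_0}\|^2\le\|(\wt\cT^{k_0}\otimes\mathrm{id})(Y^{\sharp*}Y^\sharp)\|\le L\sup_w\|Y_w\|^2+LN^{-10}.\qedhere$$
\end{proof}

\section{Local law on large scales}\label{sec:large}

\subsection{Gaussian calculus}

On $L^2$ of the Gaussian measure, multiplication by $g_a$ is $\partial_a+\partial_a^*$, and $[\partial_a,\partial_b^*]=\delta_{ab}$. Write $\|\cdot\|_K$ for the norm of an operator on vector valued polynomials of degree at most $K$. On these,
\be\label{ccr}
\Big\|\sum_a\partial_a^*\psi_a\Big\|^2\le(K+1)\sum_a\|\psi_a\|^2,\qquad\sum_a\|\partial_a\psi\|^2\le K\|\psi\|^2 .
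\ee
For multiplication by an operator valued function $Y(g)$, H\"older's inequality and hypercontractivity \cite{Nu} give
\be\label{hyper}
\|Y\|_K\le C\big(\E\|Y(g)\|^{2K+2}\big)^{1/(2K+2)}.
\ee
In the other direction, suppose that $Y(g)$ is a matrix of size at most $N^C$. Suppose that $Y$ and $Y^*$ raise the degree by at most $K/(\log N)^3$, up to errors of norm $e^{-(\log N)^4}$. Then
\be\label{back}
\|Y(g)\|\prec\|Y\|_K+N^{-p}\qquad\text{for every fixed }p .
\ee
To see this, write $\E\tr(Y^*Y)^q$, with $q=\lceil(\log N)^2\rceil$, as a sum of expectations in constant vectors, and apply Markov's inequality.

\subsection{The limiting density and the bath}

Let $\gamma_0>0$ be a small constant and $\gamma=\gamma_0/2$. In the rest of this section $N^{-\gamma_0}\le\eta\le1$ and $|E|\le C$. We may replace resolvents by polynomials of degree $\eta^{-1}(\log N)^2$. The error is negligible when $\|X\|\le3$. By \eqref{basic} and \eqref{hyper} it is also negligible in $\|\cdot\|_K$ for $K=N^{2\gamma_0}$.

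\begin{lemma}\label{lem:global}
There is a compactly supported probability measure, with Stieltjes transform $m_n$, such that $|\la x,Gx\ra-m_n(z)|\prec N^{-1/2}$ for every deterministic unit vector $x$.
\end{lemma}

\begin{proof}
Let $p$ be a polynomial of degree $q$, bounded by $1$ on a large fixed interval, and let $\pi$ be a permutation of the particles. Extend $H$ to the full tensor space by \eqref{defH}. By Wick's formula, $\E\,\tau(\pi p(H))$ is a polynomial in $1/N$ of degree at most $q+n$. By \eqref{basic} it is bounded at every $N\ge Cq^2$. Markov's inequality for derivatives of polynomials then shows, as in \cite{CGTH}, that it is within $Cq^4/N$ of its limit. Summing over $\pi$ gives the limiting measure, and $|\E m-m_n|\le N^{-1/2}$.

The law of $H$ is invariant under $U(N)$, which acts irreducibly on $\cH$. So $\E G$ is a scalar. Finally, $\la x,Gx\ra$ is $C/(N\eta^2)$-Lipschitz in $g$.
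\end{proof}

We single out particle $1$. On $\wt\cH=\C^N\otimes\cR\supset\cH$ we have
$$O_a=b_a+O_a^\circ,\qquad b_{(y,y')}=2^{-1/2}(\zeta_y\otimes\sfc_{y'}+\zeta_{y'}\otimes\sfc_y),$$
where $O_a^\circ$ acts only on $\cR$. Let $\wt H=\sum g_aO_a$ on $\wt\cH$, and let $\wt G$ be its resolvent. We apply Section \ref{sec:free} with $H^\circ=\sum g_aO_a^\circ$. Note that $H^\circ$ and the bath $\sum g_ab_a$ are built from the \emph{same} Gaussians.

Let $\bb=\sum_ab_a\otimes|a\ra$ and $\bo=\sum_aO_a^\circ\otimes|a\ra$. A product such as $\bo^*Y\bb$ has two readings. The \emph{direct} one is $\sum_aO_a^\circ Yb_a$. The \emph{crossed} one is $\sum_{a,a'}O_a^\circ Yb_{a'}\otimes|a'\ra\la a|$, where the row and the column use different copies of the index space.

\begin{lemma}\label{lem:bath}
The following hold up to errors $O_\prec(N^{-1/2})$ in norm.
\begin{enumerate}
\item[\rm(i)] $\bb^*\wt G\bb$ equals $\cS_0(M)$ in the direct reading and $0$ in the crossed one.
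\item[\rm(ii)] The maps $Y\mapsto\tau_1(\im\wt G\,Y\im\wt G)$ and $Y\mapsto\la0|\im G_fY\im G_f|0\ra$ agree on $\cR\otimes\overline\cR$.
\item[\rm(iii)] $m(z)=\tau(M)$.
\end{enumerate}
If $\im m_n(z)\ge2\kappa$ and $\eta\le\eta_*$, there is a deterministic $\sigma_0$ with $c\le\im\sigma_0\le|\sigma_0|\le C$ such that, in both readings,
\be\label{eth}
\|\eta^2\wt G(\cS_0(M)-\sigma_0)\wt G\|+\|\eta\wt G\,\bo^*\wt G\bb\|\prec\sqrt\eta .
\ee
\end{lemma}

\begin{proof}
We write $\approx$ for equality up to $K^C/N$ in $\|\cdot\|_K$, with $K=N^{2\gamma_0}$. The length of a word in the full Fock space is counted in the degree. Define operators acting on particle $1$ and on the Gaussian space by
$$\ell_y=2^{-1/2}\sum_u\zeta_u^{(1)}(\partial_{yu}+\partial_{uy}),\qquad\bL=\sum_y\ell_y^*\otimes\la y| .$$
Then $\wt H=H^\circ+\sum_y\sfc_y(\ell_y+\ell_y^*)$. In the basis of matrix units, $\sum_{u,u'}\zeta_u\zeta_{u'}\otimes|u'\ra\la u|$ is $1/N$ times a flip. So
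\be\label{cross}
\Big\|\sum_{u,u'}\zeta_u\zeta_{u'}\otimes|u'\ra\la u|\Big\|=\frac1N .
\ee
The commutation relations and \eqref{zeta} give
\begin{align*}
\ell_y\ell_{y'}^*&=\delta_{yy'}+\zeta_{y'}\zeta_y+\tfrac12\sum_{u,u'}\zeta_u\zeta_{u'}(\partial_{y'u'}+\partial_{u'y'})^*(\partial_{yu}+\partial_{uy}),\\
[H^\circ,\ell_y^*]&=\frac{\sqrt2}N\sum_{i\ne j,\ i,j\ge2}\zeta_y^{(i)}F_{1j}.
\end{align*}
With \eqref{cross} and \eqref{ccr} we obtain
\be\label{cuntz}
\bL^*\bL\approx1,\qquad H^\circ\bL\approx\bL H^\circ,\qquad\bL^*\bb\approx0 .
\ee

\emph{One copy.} Put $p_0=1-\bL\bL^*$ and define
$$\cJ\big(|y_1\cdots y_k\ra\otimes\psi\big)=\ell_{y_1}^*\cdots\ell_{y_k}^*p_0\psi .$$
This map preserves the degree. By \eqref{cuntz} we have $\bL^*p_0\approx0$ and $p_0^2\approx p_0$. The sum defining $\cJ\cJ^*$ then telescopes, and
$$\cJ\cJ^*\approx1,\qquad\cJ^*\bb\approx|0\ra\otimes\bb,\qquad H^\circ\cJ\approx\cJ H^\circ,\qquad\wt H\cJ\approx\cJ H_f .$$
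Approximate intertwining passes to a bounded polynomial of degree $q$ at the cost of a factor $Cq^3$. This is seen by a Chebyshev expansion, applied to the compressions to degree at most $K$. Hence $\wt G\cJ\approx\cJ G_f$. Using an independent copy of the full Fock space, we get in the same way $M\cJ\approx\cJ M$. The operators $\sfc_y$ and $\bo$ commute with $\cJ$ exactly.

It follows that $\bb^*\wt G\bb\approx\bb^*M\bb$. Since $M$ does not act on particle $1$, \eqref{cross} shows that this is $\approx\cS_0(M)$ in the direct reading and $\approx0$ in the crossed one. Now (i) follows from \eqref{back}. Likewise, for a constant $\sigma_0$,
\be\label{transfer}
\begin{aligned}
\wt G(\cS_0(M)-\sigma_0)\wt G&\approx\cJ G_f(\cS_0(M)-\sigma_0)G_f\cJ^*,\\
\wt G\bo^*\wt G\bb&\approx\cJ G_f\bo^*G_f|0\ra\bb .
\end{aligned}
\ee

\emph{Two copies.} We now work on the space of matrices on $\wt\cH$, with the normalized Hilbert--Schmidt norm. A prime denotes action by right multiplication. Let $\iota Y=1\otimes Y$, so that $\iota\iota^*=\sK_{11'}$, and put
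$$\cJ_2\big(|y_1\cdots y_k\ra\otimes Y\big)=\ell_{y_1}^*\cdots\ell_{y_k}^*\,\iota Y .$$
We have $\tau(\zeta_y\zeta_u)=N^{-2}\delta_{yu}$, and each normalized partial trace of $\sK$ equals $N^{-2}$. Therefore
\be\label{small2}
\bL^*\iota,\quad\bL'^*\iota,\quad\sum_y\zeta_y^{(1')}\iota\otimes\la y|,\quad\sK_{1j'}\bL\ \ (j\ge1),\quad\sK_{1j'}\iota,\ \sK_{j1'}\iota\ \ (j\ge2)
\ee
are all $\approx0$. As before, $\wt H\cJ_2\approx\cJ_2H_f$, and $\iota^*\cJ_2\approx\la0|$.

On the right side, creation operators commute with all $\ell_y^*$, and $\ell_y'^*\iota=\ell_y^*\iota$. So $\ell_y'^*$ appends the letter $y$ at the right end of the word. The remaining commutators are
$$[\ell_y',\ell_u^*]=\delta_{yu}\sK_{11'}+\zeta_u^{(1')}\zeta_y^{(1)},\qquad[H^{\circ\prime},\ell_u^*]=\sqrt2\sum_{i\ne j,\ i,j\ge2}\zeta_u^{(i')}\sK_{1j'} .$$
Move $\ell_y'$ and $H^{\circ\prime}$ through the word. The factor $\zeta_u^{(1')}$ commutes with the $\ell^*$ to its right, and so it reaches $\iota$. Each $\sK_{1j'}$ stands immediately to the left of $\bL$ or of $\iota$. By \eqref{small2}, the only commutator term that survives is $\delta_{yu}\sK_{11'}\iota$ at the last letter, and it removes this letter. Hence $\wt H'\cJ_2\approx\cJ_2H_f'$, where $H_f'$ is built from right creation operators. Taking polynomials of both operators and compressing by $\iota$ proves (ii).

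The same argument gives $\tau(\wt G)\approx\tau(M)$. On $\wt\cH$ we have $P_n=(1\pm\sum_{j\ge2}F_{1j})/n$. The matrix $F_{1j}$ lies in the range of $\sK_{j1'}$. This projection commutes with all $\ell_y^*$, so $\sK_{j1'}\cJ_2\approx0$ by \eqref{small2}. Thus $\tau(F_{1j}\wt G)\approx0$, and (iii) follows.

\emph{Proof of \eqref{eth}.} The quantities $\tau(M)$ and $\tau(\cS_0(M)\im M)$ are $C/(N\eta^3)$-Lipschitz in $g$. Use (iii) and Lemma \ref{lem:global}. Outside an event of probability $e^{-\sqrt N}$, we have $\tau(\im M)\ge\kappa$, and $\tau(\cS_0(M)\im M)/\tau(\im M)$ is within $N^{-1/2}$ of a constant $\sigma_0$. The bound $|\sigma_0|\le C$ follows from Lemma \ref{lem:bounds}. Since $\cS_0$ is positive semidefinite, $\im\sigma_0\ge c\kappa$. Now combine \eqref{transfer} with Lemma \ref{lem:free}, \eqref{hyper} and \eqref{back}. Exchanging an outer $G_f$ for $G_f^*$ only multiplies by a unitary.
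\end{proof}

We can now prove the existence of $\varrho_n$. Suppose that $\im m_n(z)\ge2\kappa$ and $\eta$ is small, and choose $N$ of order $(2/\eta)^{1/\gamma_0}$. Lemmas \ref{lem:global}, \ref{lem:bath}(iii) and \ref{lem:free}(i), with Cauchy's estimate, give $|m_n'(z)|\le|\log\eta|^{C(\kappa)}$. So $(\im m_n-2\kappa)_+$ extends continuously to the real axis for every $\kappa>0$. Hence so does $\im m_n$, and the limiting measure has a continuous density $\varrho_n$.

\begin{proposition}\label{prop:entry}
The conclusions of Theorem \ref{thm:full} hold for $\eta\ge N^{-\gamma_0}$, for any $\beta\le\gamma/60$.
\end{proposition}

\begin{proof}
The bounds on $\la x,Gx\ra$ follow from Lemma \ref{lem:global}. On $\cH$ we have $O_a=\frac n2P_nb_aP_n$, and $P_n$ commutes with $\wt G$ and with $O_a$. Lemmas \ref{lem:bath}(i) and \ref{lem:bounds} therefore give $\|\cS(\im G)\|\prec1$. By \eqref{modG}, $\|\cS(|G|)\|\prec1$. Since $|v|\le C/N$, by \eqref{shift} we may set $v=0$ below.

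Let $Y$ be either $\cS(G)-\frac n2\sigma_0$ or $\sum_{a,b}O_aGO_b\otimes|b\ra\la a|$. Then $\|Y\|\prec1$. Apart from the constant, $Y$ is the compression of $\frac n2(\bb+\bo)^*\wt G\bb$ to $\cH$. So Lemma \ref{lem:bath} gives $\|QYQ\|\prec\sqrt\eta$. Splitting at $Q=\eta^{1/3}$ yields $\|Q^{1/2}YQ^{1/2}\|\prec\eta^{1/6}$. This proves (E) and $\sigma=\frac n2\sigma_0+o(1)$. Since $\|\cE\|_1\prec d$, we also get $\|\cE\|_2\prec\eta^{1/12}\sqrt d$, which is (D).

On $\cH\otimes\overline\cH$ we have $\cS=n^2(n-1)^2P_n\tau_1\tau_2(\cdot)P_n$. As an operator, it lies between $0$ and $n^4$ times the compression of $\tau_1$. Lemmas \ref{lem:bath}(ii) and \ref{lem:free}(ii) then give
$$s_2\big((Q\otimes\bar Q)\,\cS\,(Q\otimes\bar Q)\big)\prec\eta^2 .$$
Put $q=\eta^{2/5}$. The part of $\Phi$ with all four legs in $\{Q\ge q\}$ has $s_2\prec\eta/q^2$. The remainder has norm $\prec\sqrt q$, because $\Phi(1)\prec Q$ and
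$$\Big\|\sum Y_a\otimes Y_a'\Big\|^2\le\Big\|\sum Y_aY_a^*\Big\|\,\Big\|\sum Y_a'^*Y_a'\Big\|.$$
So $s_2(\Phi)\prec\eta^{1/5}$. By \eqref{zeta}, $\|\sum O_a\otimes O_a\|\le CN^{-2}$. This proves (C).

Finally, \eqref{basic} gives $\sum_{a,b}(\tr O_aO_b)^2\le CD^2/N^2$. Hence $\|\Delta\|_2\le CD/(N\eta)\le\mu d$, which is (B).
\end{proof}

\section{Local law on small scales}\label{sec:small}

Fix $\alpha$, and take $\beta=\min\{\gamma/60,\alpha/40\}$. The next proposition, applied a bounded number of times after Proposition \ref{prop:entry}, proves Theorem \ref{thm:full}. Theorem \ref{thm:law} follows from (A) and Lemma \ref{lem:global}.

\begin{proposition}\label{prop:step}
There is $\delta>0$ with the following property. Put $T=N^\delta$ and let $\eta_0\le\eta_*T^{-2}$. If (A)--(E) hold for $\eta_0\le\eta\le\eta_*$ on an interval $I$, then they hold for $\max\{\eta_0T^{-1/2},N^\alpha/D\}\le\eta\le\eta_*$ on every compact subinterval of the interior of $I$.
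\end{proposition}

In the proof, the exponents in $T^C$ depend only on $n$ and $\beta$. We choose $\delta$ last, so that every such factor is at most $\e^{-1/10}$.

\subsection{Setup}

Let $\eta'$ be the new height, and put $s=T\eta'$, $\theta=1/T$, $d=Ds$ and $d'=D\eta'$. Fix $E$. We condition on a realization of $H$ for which the hypotheses and Lemma \ref{lem:cons} hold with factors $N^\nu$ in place of $\prec$. From now on $g$ is a new Gaussian vector, and $\prec$ allows a factor $N^{C\nu}$, where $\nu$ is arbitrarily small. Put $v=v(E+is)$ and
$$H'=H+\sqrt s\sum_ag_a(O_a-v_a),\qquad G'(z)=(H'-z)^{-1}.$$

It suffices to prove (A)--(E) for $H'$ at $E+i\eta'$, simultaneously for all $E$. Indeed, $H'+\sqrt s\,v\cdot g$ does not depend on $E$, and it has the law of $\sqrt{1+s}\,H$. The map $E\mapsto E+\sqrt s\,v(E+is)\cdot g$ is continuous and moves points by $o(1)$. So its image covers the smaller interval. The dilation changes all quantities by factors $1+o(1)$.

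Let $t$ range over the dyadic multiples of $\eta'$ in $[\eta',s]$, and put $z_t=E+it$. By (A) and Brouwer's theorem there are points
$$\omega_t=z_t+s\sigma_t,\qquad\sigma_t=\sigma(\omega_t),\qquad|\omega_t-E|\le Cs,\qquad\im\omega_t\asymp s .$$
We normalize by $R=|G(\omega_{\eta'})|^{1/2}$ and redefine
\begin{gather*}
Q=sR^2,\qquad B_a=\sqrt s\,R(O_a-v_a)R,\\
M_t=R^{-1}G(\omega_t)R^{-1},\qquad\wh G_t=R^{-1}G'(z_t)R^{-1}.
\end{gather*}
We define $\Phi$, $Z$, $\cC$ and $\Delta$ from these $B_a$ and $Q$. The matrices $M_t^{\pm1}$ are bounded and commute with $Q$, and $U=M_{\eta'}$ is unitary. By \eqref{shift} and Lemma \ref{lem:cons}, the bounds (B)--(E), \eqref{cons1} and \eqref{cons2} remain valid. For each $t$, (D) and (E) now refer to $\cE_t=\Phi(M_t)-\sigma_tQ$ and $Z(M_t)$. We also have
\be\label{ward}
\im M_t=\frac{\im\omega_t}s\,M_t^*QM_t,\qquad\wh G_t^{-1}=M_t^{-1}+\sigma_tQ+V,\qquad V=\sum_ag_aB_a .
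\ee

Primes denote the quantities of Definition \ref{def:par} for $H'$ at $z_{\eta'}$, for the moment with the old vector $v$. With $J=\sqrt\theta\,R^{-1}|G'(z_{\eta'})|^{1/2}$ and $\wh G=\wh G_{\eta'}$ we have
\be\label{newold}
\begin{gathered}
Q'=J^*QJ,\qquad B_a'=\theta^{-1/2}J^*B_aJ,\\
\Phi'(U')=J^*\Phi(\wh G)J,\qquad Z'(U')=J^*Z(\wh G)J .
\end{gathered}
\ee
We claim that
\be\label{JP}
\|J\|\prec1,\qquad JJ^*\prec\theta\cP,\qquad\text{where }\ \cP=1+\sum_t\im\wh G_t .
\ee
For $u\ge s$ let $R_u=|G(E+iu)|^{1/2}$. By $\Phi(1)\prec Q+\e$ and the Khintchine inequality,
$$\|R_u(H'-H)R_u\|\prec(s/u+\e)^{1/2}.$$
So for $u\ge N^{C\nu}s$ a Neumann series gives $\im G'(E+iu)\le2R_u^2\le CR^2$. By \eqref{modG}, $|G'(E+is)|\prec R^2$. Now \eqref{JP} follows from the scalar inequalities
$$\theta|G'(z_{\eta'})|\le|G'(E+is)|,\qquad|G'(z_{\eta'})|\le C|G'(E+is)|+C\sum_t\im G'(z_t).$$

\subsection{Factorization of the resolvent}

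We estimate operators on the Gaussian space in the norm $\|\cdot\|_K$, with $K$ of order $T(\log N)^{20}$, and we omit the subscript. Thus $K\prec T$. Write $V=A+A^*$, where now $A=\sum_aB_a\partial_a$. The function $\|V(g)\|$ has mean $\prec1$ and Lipschitz constant $\prec\e^{1/4}$. So $\|V\|\prec1$ by \eqref{hyper}. Since $A$ is the part of $V$ that lowers the degree, $\|A\|\prec1$ as well.

Fix $t$ and omit it from the notation. The commutation relations give
$$AMA^*=\sigma Q+\Upsilon,\qquad\Upsilon=\cE+\sum_{a,b}B_aMB_b\,\partial_b^*\partial_a,\qquad\|\Upsilon\|\prec K\e .$$
By \eqref{ward},
\be\label{fact}
\wh G^{-1}=(1+AM)M^{-1}(1+MA^*)-\Upsilon .
\ee
Put $S_+=MA^*$ and $S_-=M^*A^*$. By \eqref{ward}, \eqref{ccr} and \eqref{cons1},
$$S_\pm^*QS_\pm\le(1-c\theta)Q+O_\prec(K\e),\qquad S_\pm^*S_\pm\prec K(Q+\e).$$
Thus $S_\pm$ contracts the quadratic form $Q+\sqrt\e$ by a factor $1-c\theta$. Hence $\|S_\pm^j\|\le T^C(1-c\theta)^j$, and $\Omega_\pm=(1+S_\pm)^{-1}$ has norm at most $T^C$. We truncate these series after $T(\log N)^5$ terms, and the Neumann series for \eqref{fact} after $(\log N)^5$ terms. We obtain
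\be\label{expand}
\wh G=G_0+G_0\Upsilon G_0+O(T^C\e^2),\qquad G_0=\Omega_+M\Omega_-^* .
\ee
The truncation also shows that $\wh G$ and $\wh G^*$ raise the degree by at most $T(\log N)^{11}$, up to $e^{-(\log N)^4}$. So \eqref{back} applies. In particular $\|\wh G(g)\|\prec T^C$.

Let $x$ be a unit vector depending only on $H$. By \eqref{ccr} and \eqref{cons2}, $\|\la x|S_\pm\|\prec\sqrt K\e^{1/4}$. Therefore, for any matrix $Y$ depending only on $H$,
\be\label{iso}
|\tr Y(\wh G_t-M_t)|\prec T^C\e^{1/4}\|Y\|_1 .
\ee

Let $\bB=\sum_aB_a\otimes|a\ra$. The direct and crossed readings of $\bB^*Y\bB$ are $\Phi(Y)$ and $Z(Y)$. Put $Z_1=\bB^*MA^*$ and $Z_2=AM\bB$. Both are contractions of $Z(M)$ with one creation or annihilation operator, so their norms are $\prec\sqrt K\e$.

A \emph{word} is a product of bounded matrices depending only on $H$, of at most one factor $\bB$, and of a bounded number of factors $A^*$. The number of factors $A^*$ is its \emph{length}. Let $\Phi^\circ$ be $\Phi$ with its leading spectral component removed. The following lemma is proved in Section \ref{sec:err}.

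\begin{lemma}\label{lem:deep}
There is $j_0=j_0(n,\beta)$ such that every word $\sW$ of length at least $j_0$ satisfies
$$\|Y\sW\|\prec T^C\e^{5/2}$$
when $Y$ or $Y^*$ is one of $\cE_t$, $Z(M_t)$, $Z_1$, $Z_2$, $\Upsilon$. If $\Theta$ is $\Phi^\circ$ or $\cC$, and $\sW$ acts on the first tensor factor, then $\|\Theta\sW\|\prec T^C\e^{10}$.
\end{lemma}

The lemma is used through the following inequality. For any operator $Y$ supported on degrees at most $K$,
\be\label{key}
\|Y\cP Y^*\|\prec\|Y\|^2+T^C\Big(\e\|Y\|^2+\|Y\|\max_{t,\pm}\|YS_{t,\pm}^{j_0}\|\Big).
\ee
Indeed, $\Omega_\pm=\sum_{j<j_0}(-S_\pm)^j+(-S_\pm)^{j_0}\Omega_\pm$, and $\|S_\pm\|\prec1$. Insert this in \eqref{expand}. The point of \eqref{key} is that the main term contains no power of $T$.

\subsection{Proof of Proposition \ref{prop:step}}

\emph{The Green function.} By \eqref{iso} and \eqref{cons1},
$$\la x,G'(z_{\eta'})x\ra=\la x,G(\omega_{\eta'})x\ra+O_\prec(T^C\e^{1/4}).$$
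This proves the statements on $G$ in (A), and it gives $\tr Q'^2\asymp d'$. By \eqref{JP} and \eqref{iso}, $\tr Q'\prec d'$. The new mean velocity satisfies $v_w'-v_w=\sqrt{\eta'}\tr(B_w'Q')/\tr Q'^2$. By \eqref{cons2} this is $\prec T^C\e^{10}\sqrt{\eta'}$. By the same computation as in \eqref{shift}, the change from $v$ to $v'$ is negligible in (B)--(E). So we keep $v$.

\emph{Proof of (E).} Let $X=\bB^*\wh G\bB-\sigma Q$ in the direct reading and $X=\bB^*\wh G\bB$ in the crossed one. Let $X_0$ be $\cE$ or $Z(M)$, respectively. We have $\bB^*\Omega_+=\bB^*-Z_1\Omega_+$ and $\Omega_-^*\bB=\bB-\Omega_-^*Z_2$. So \eqref{expand} gives
\be\label{X}
X=X_0-Z_1\Omega_+M\bB-\bB^*M\Omega_-^*Z_2+\bB^*M\Omega_-^*\Upsilon\Omega_+M\bB+O(T^C\e^2).
\ee
In particular, for every $t$,
\be\label{crude}
\|\Phi(\wh G_t)-\sigma_tQ\|\prec T^C\e .
\ee
By Lemma \ref{lem:deep} we may truncate each $\Omega_\pm$ in \eqref{X} after $j_0$ terms, with an error $T^C\e^2$. What remains is a bounded number of terms $X_i$. Each has norm $\prec K\e$ and changes the degree by a fixed amount. By Lemma \ref{lem:deep} again,
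$$\|X_iS_\pm^{j_0}\|+\|X_i^*S_\pm^{j_0}\|\prec T^C\e^2 .$$

Compress all operators to degree at most $K$. Apply \eqref{key} to $Y=|X_i|^{1/2}$ and to $Y=|X_i^*|^{1/2}$, using $\||X_i|^{1/2}\sW\|^2\le\|\sW\|\,\|X_i\sW\|$. By polar decomposition, $\|\cP^{1/2}X\cP^{1/2}\|\prec K\e$ for the compressed operators. The compression does not affect the moments $\E\tr(X^*\cP X\cP)^q$ used in \eqref{back}, up to negligible errors. So the same bound holds pointwise in $g$. By \eqref{JP},
$$\|J^*XJ\|\prec\theta K\e\prec\e .$$
In view of \eqref{newold}, this says that $\|Z'(U')\|+\|\Phi'(U')-\sigma_{\eta'}Q'\|\prec\e$. Hence $\sigma'=\sigma_{\eta'}+O_\prec(\e)$. This proves (E) and completes (A).

\emph{Proof of (C).} Let $\Theta$ be $\Phi^\circ$ or $\cC$. By \eqref{newold}, the new operator is obtained by conjugating the old one with $\theta^{-1/2}J\otimes\bar J$ or $\theta^{-1/2}J\otimes J$. Conjugation does not increase the rank of $\Phi-\Phi^\circ$. Use $\|J\|\prec1$ on the second factor and $JJ^*\prec\theta\cP$ on the first. The conjugate of $\Theta$ then has norm
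$$\prec\big\||\Theta|^{1/2}(\cP\otimes1)|\Theta|^{1/2}\big\|\prec\e^5+T^C(\e^6+\e^{5/2}\e^5)\prec\e^5,$$
by \eqref{key}, Lemma \ref{lem:deep} and \eqref{back}.

\emph{Proof of (D).} Put $q=\Phi(Q)$. By \eqref{ward}, $q=\chi Q+\cE_0$, where $\chi=1-O(\theta)$ and $\cE_0$ is a bounded multiple of $\im\cE_{\eta'}$. We have $s_2(\Phi)\prec\e^5$, $\|\Phi\|\prec1$ and $\tr Qq\asymp\|Q\|_2^2$. So $Q$ has a non-negligible overlap with the leading eigenvector of $\Phi$, and
\be\label{rankone}
\Phi(Y)=q\,\frac{\tr qY}{\tr Qq}+\Phi_1(Y),\qquad\|\Phi_1(Y)\|_2\prec\e^5\|Y\|_2 .
\ee
Moreover $\|q\|\prec1$ and $\|q\|_1\prec d$.

Since $\wh G-U=-U(V+\sigma Q)\wh G$ and $\|V\|_2\prec\sqrt d$, we have $\|\wh G-U\|_2\prec T^C\sqrt d$. Apply \eqref{rankone} to $\wh G-U$, and bound the scalar coefficient by \eqref{iso}. This gives
$$\Phi(\wh G)=c_1Q+\cE_{\eta'}+c_2\cE_0+Y_1,\qquad|c_2|\prec1,\qquad\|Y_1\|_2\prec T^C\e^5\sqrt d .$$
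For $Y$ depending only on $H$, \eqref{JP} and \eqref{iso} give
$$\|J^*YJ\|_2^2\prec\theta\tr(YY^*\cP)\prec\theta\|Y\|_2^2 .$$
So $\Phi'(U')$ is within $O_\prec(\e^4\sqrt{d'})$ of a multiple of $Q'$ in $\|\cdot\|_2$. This is (D).

\emph{Proof of (B).} Let $e=Q/\|Q\|_2$. We consider tensors with two or four legs, half of type $\cH$ and half of type $\overline\cH$. A \emph{contraction} pairs two legs of opposite type with $e$. The next lemma is also proved in Section \ref{sec:err}.

\begin{lemma}\label{lem:tensor}
Let $\xi$ be a tensor with $k\in\{2,4\}$ legs that depends only on $H$. Suppose that all its contractions have norm $\prec\e\|\xi\|_2$. Then applying $J^*$ to every leg (conjugated on the legs of type $\overline\cH$) gives a tensor of norm $\prec\theta^{k/2}\|\xi\|_2$.
\end{lemma}

By \eqref{newold}, $\cC'=\theta^{-1}(J\otimes J)^*\cC(J\otimes J)$, and this map sends $\cV$ to $\cV'$. So it suffices to bound the image of $\Delta$. The two contractions of $\Delta$ within a tensor factor vanish. Decompose $\Delta$ orthogonally with respect to the two other pairs of legs:
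$$\Delta=\Delta_0+e\otimes Y+Y'\otimes e,\qquad Y,Y'\perp e .$$
There is no $e\otimes e$ term, because $\Delta\perp(Q\otimes Q)F$. The corresponding contraction of $\cC$ is $\Phi(e)$. With \eqref{CG} this gives
$$\|Y\|_2+\|Y'\|_2\prec\min\{1,\|\Delta\|_2\}\prec\sqrt{\mu d}.$$
Two contractions of $\Delta_0$ vanish. The other two are at most $2\|e\|^2\|\Delta\|_2\le C\|\Delta\|_2/d$. Lemma \ref{lem:tensor}, applied with $\|\Delta\|_2$ as the normalization for $\Delta_0$, and $\|J^*eJ\|_2\asymp\sqrt\theta$ yield
$$\|\Delta'\|_2\prec\theta\|\Delta\|_2+\sqrt\theta\sqrt{\mu d}\prec\mu d'+\sqrt{\mu d'} .$$
This completes the proof of Proposition \ref{prop:step}. \qed

\section{Estimates of error terms}\label{sec:err}

We keep the notation of Section \ref{sec:small}.

\begin{proof}[Proof of Lemma \ref{lem:deep}]
\emph{Decoupling.} Let $j_1=\lceil4n/\beta\rceil$. Let $\Psi$ be a composition of $j_1$ maps $Y\mapsto\Phi(W_i^*YW_i)$ with bounded matrices $W_i$. The map $\Phi$ is bounded by $O_\prec(1)$ in both $\|\cdot\|$ and $\|\cdot\|_1$. So is the rank one term in \eqref{rankone}, and hence so is $\Phi_1$. Substitute \eqref{rankone} in one factor after another, starting from the outermost. This gives
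$$\Psi(Y)=\sum_{i\le j_1}x_i\tr(f_iY)+\Psi_1(Y),\qquad\|x_i\|\prec1,\quad\|f_i\|\prec d^{-1},\quad\|f_i\|_1\prec1 .$$
The remainder $\Psi_1$ contains $j_1$ factors $\Phi_1$. Its completely bounded norm is $\prec D^2\e^{5j_1}\le N^{-10n}$, and we omit it. For $Y$ acting on $\cH$ and an auxiliary space, we conclude that
\be\label{dec}
\|(\Psi\otimes\mathrm{id})Y\|\prec\max_i\|(\tr(f_i\,\cdot)\otimes\mathrm{id})Y\|\prec d^{-1/2}\|Y\|_2 .
\ee

Suppose that $Y$ does not act on the Gaussian space. Applying \eqref{ccr} to each factor $A^*$ of a word, we bound $\|Y\sW\|^2$ by $T^C$ times the norm of the following matrix. Start from $Y^*Y$ and read $\sW$ from left to right. Conjugate by each bounded matrix, and apply $\Phi\otimes\mathrm{id}$ for each $A^*$. For the factor $\bB$, apply $\Phi\otimes\mathrm{id}$ if $Y$ does not act on its index, and apply $Y'\mapsto\bB^*Y'\bB$ if it does. Each of these steps is bounded by $O_\prec(1)$ in both $\|\cdot\|$ and $\|\cdot\|_2$. A word of length at least $2j_1$ contains a run of $j_1$ factors $A^*$ not interrupted by a step of the last kind. So \eqref{dec} gives
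\be\label{HSdeep}
\|Y\sW\|^2\prec T^Cd^{-1/2}\|Y^*Y\|_2 .
\ee

\emph{The operators $\cE$ and $Z$.} By (D) and (E), $\|\cE^*\cE\|_2\prec\e^5\sqrt d$. For $Z=Z(M)$, the $(a,a')$ block of $Z^*Z$ is $\Phi(M^*B_aB_{a'}M)$. By \eqref{rankone},
$$\|Z^*Z\|_2^2\prec\e^{10}\sum_{a,a'}\|B_aB_{a'}\|_2^2+\frac1d\sum_{a,a'}\big|\tr(MqM^*B_aB_{a'})\big|^2 .$$
The first sum is $\tr\Phi(1)^2\prec d$. The second is the squared Hilbert--Schmidt norm of a positive matrix. By \eqref{cons1} and \eqref{cons2}, that matrix has trace $\prec d$ and norm $\prec\e^{20}d$. Thus $\|Z^*Z\|_2\prec\e^5\sqrt d$. The same holds for $Z^*=Z(M^*)$. Now \eqref{HSdeep} proves the claim for $\cE$, $Z$ and their adjoints.

The operators $Z_1$, $Z_2$, $\Upsilon-\cE$ and their adjoints are obtained from $Z$ or $Z^*$ in one or both of two ways. The output index may be contracted with $\partial^*$, which costs a factor $\sqrt{K+1}$. The input index may be supplied by the gradient $\nabla=\sum_a\partial_a\otimes|a\ra$. In the latter case we commute $\nabla$ through the word, using $[\nabla,A^*]=\bB$. Either $\nabla$ reaches the right end, where it costs $\sqrt K$, or it turns one factor $A^*$ into a column $\bB$ on whose index $Z$ acts. In each resulting term at most one column is linked to $Z$. So \eqref{HSdeep} applies with $j_0=2j_1+1$.

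\emph{The operator $\Theta$.} We have $\Theta^2\le\Phi^2=\sum_{a,b}B_aB_b\otimes\bar B_a\bar B_b$, or $\Theta^2$ is the same expression without the bars. By \eqref{cons2}, the matrix $(\tr f_iB_aB_b)_{a,b}$ has norm $\prec\|f_i\|\sup_w\|B_w\|_2^2\prec\e^{20}$. Therefore
$$\|(\tr(f_i\,\cdot)\otimes\mathrm{id})\Phi^2\|\prec\e^{20}\|\Phi(1)\|\prec\e^{20},$$
and likewise without the bars. The first inequality in \eqref{dec} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tensor}]
Let $\bG$ be a tensor product of operators on the legs. Each factor is either the identity, or $\wh G_t$ or $\wh G_t^*$ for some $t$; on legs of type $\overline\cH$ we take the transpose. Call a leg \emph{active} if its factor is not the identity. By \eqref{JP}, it suffices to prove
\be\label{claim}
|\la\xi,\bG\xi'\ra|\prec1 .
\ee
Here $\xi$ and $\xi'$ depend only on $H$ and have norms $\prec1$, and their contractions over pairs of active legs have norms $\prec T^C\e$.

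We use indices $i,j$ for legs. We write $\wh G_i$, $M_i$, $\omega_i$, $z_i$, $\sigma_i$ for the corresponding quantities, conjugated if the leg carries an adjoint. Put $\theta_i=|\im z_i|/s\ge\theta$.

\emph{A scalar identity.} By \eqref{rankone} and (D), $\Phi=\chi|e\ra\la e|+O_\prec(\e^4)$. Put
$$a_i=\sqrt\chi\,eM_i,\qquad\chi_{ij}=\tr a_ia_j .$$
Apply $\Phi$ to $M_i-M_j=s^{-1}(\omega_i-\omega_j)M_iQM_j$ and pair the result with $Q$. Using (D) and $\omega_i=z_i+s\sigma_i$, we get
\be\label{scalar}
(\omega_i-\omega_j)(1-\chi_{ij})=z_i-z_j+O_\prec(\e^4s).
\ee
This holds for any two of the points $\omega_t$, $\bar\omega_t$. Taking $\omega_j=\bar\omega_i$ gives $1-\|a_i\|_2^2\asymp\theta_i$. Hence
$$\re(1-\chi_{ij})\asymp\theta_i+\theta_j+\|a_i-a_j^*\|_2^2 .$$
Let $u_{ij}=M_ieM_j$, and let $h_{ij}$ be its distance from $\C e$. We claim that
\be\label{res}
h_{ij}^2+\theta\prec|1-\chi_{ij}| .
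\ee
Suppose first that $\omega_i$ and $\omega_j$ lie in the same half plane. Then $\|a_i-a_j^*\|_2\ge\|\im a_i\|_2\ge c\|eQ\|_2$. By H\"older's inequality, $\|eQ\|_2\ge\tr Q^2/\tr Q$. So $1\prec|1-\chi_{ij}|$.

Suppose next that they lie in opposite half planes, with $\im\omega_i>0$. Apply \eqref{scalar} to $\omega_i$ and $\bar\omega_{\eta'}$. This gives $\|e(M_i-U)\|_2^2\le C\theta_i$, and similarly $\|e(M_j-U^*)\|_2^2\le C\theta_j$. Since $UeU^*=e$, we get $h_{ij}^2\le C(\theta_i+\theta_j)$. This proves \eqref{res}.

\emph{Integration by parts.} We prove \eqref{claim} by induction on the number of active legs. On an active leg $i$ use $\wh G_i=M_i-M_i(V+\sigma_iQ)\wh G_i$. Put $\phi_a=\la\xi,M_iB_a\bG\xi'\ra$, with $M_iB_a$ acting on leg $i$. Then
$$\sum_ag_a\phi_a=\sum_a\partial_a^*\phi_a+\sum_a\partial_a\phi_a .$$
Meyer's inequality \cite[Section 1.5]{Nu} bounds the $L^p$ norm of the first sum by $C_p$ times the $L^p$ norms of $(\sum|\phi_a|^2)^{1/2}$ and $(\sum|\partial_b\phi_a|^2)^{1/2}$. Both are $\prec T^C\e^{1/4}$, by \eqref{cons1} and \eqref{cons2}.

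In the second sum, the derivative of $\wh G_i$ cancels the term $\sigma_iQ$, by \eqref{crude}. The derivative on another active leg $j$ produces the operator $\cC$ on the legs $i,j$ if they have the same type. This is negligible by (C). If they have opposite types, it produces $\Phi$. Let $\bG^{(i)}$ and $\bG^{(ij)}$ denote $\bG$ with the indicated factors removed. We obtain
\be\label{ibp}
\la\xi,\bG\xi'\ra=\la\xi,M_i\bG^{(i)}\xi'\ra+\chi\sum_j\la\xi|M_i\wh G_j|e\ra\,\bG^{(ij)}\,\la e|\wh G_i\wh G_j|\xi'\ra+O_\prec(T^C\e^{1/4}).
\ee
The sum runs over the active legs of type opposite to $i$, and $e$ sits on the legs $i,j$. The identity \eqref{ibp} does not use the assumption on contractions.

The first term on the right is $\prec1$ by the induction hypothesis. For the others, fix a basis vector for the remaining legs. We have $\|Ye\|_1\le\|Y\|_2$ for any matrix $Y$. So by \eqref{iso} we may replace $\la\xi|M_i\wh G_j|e\ra$ by $\la\xi|u_{ij}\ra$. Next apply \eqref{ibp} on the two legs $i,j$, with $e$ in place of $\xi$, and use \eqref{iso} again. Solving the resulting linear equation gives
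$$\la e|\wh G_i\wh G_j|\xi'\ra=\frac{\la u_{ij}^*|\xi'\ra}{1-\chi_{ij}}+O_\prec(T^C\e^{1/4}).$$
Both estimates are relative to the norm of each slice, so they hold in norm for the tensors on the remaining legs.

The tensors $\la\xi|u_{ij}\ra$ and $\la u_{ij}^*|\xi'\ra$ depend only on $H$. By the assumption on contractions, their norms are $\prec h_{ij}+\sqrt\theta$. After division by this number, they satisfy the assumptions of \eqref{claim} on the remaining legs. By the induction hypothesis and \eqref{res}, the $j$-th term in \eqref{ibp} is
$$\prec\frac{h_{ij}^2+\theta}{|1-\chi_{ij}|}\prec1 .$$
This proves \eqref{claim} and the lemma.
\end{proof}

\end{document}
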